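\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Subpolynomial Local Computation Algorithms\\ for Tree Coloring and Sparse Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brandt, Grunau and Rozho\v{n} (PODC 2021) showed that coloring an $n$-vertex tree of large constant
degree with a fixed number of colors takes $\Theta(n)$ probes per query, if the algorithm is
deterministic and explores the tree from the queried vertex.
They asked for either a polynomial lower bound or an efficient algorithm in the randomized case.
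The best randomized algorithms known to us make $n^{1-\delta}$ probes, where $\delta$ tends to zero as
the degree grows.

In this work we show that the answer is $2^{(\log n)^{1/2+o(1)}}$.
We give a local computation algorithm that $3$-colors every bounded-degree forest with
$2^{O(\sqrt{\log n}\,\log\log n)}$ probes and a polylogarithmic seed.
We also prove that $2^{\Omega(\sqrt{\log n})}$ probes are necessary for any fixed number of colors.
The upper bound extends to orienting bounded-degree graphs of arboricity $\alpha$ with out-degree
$2\alpha$, and to satisfying \emph{every} constraint of a feasible sparse linear program up to an
additive $\eps$.
The main tools are a query tree arranged in levels, random walks and multiplicative weights.
\end{abstract}

\section{Introduction}\label{Sec:intro}

A \emph{local computation algorithm} (LCA)~\cite{RTVX11,ARVX12} gives query access to a solution of a
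large instance without computing all of it.
Asked for the color of one vertex, say, it probes a small part of the graph and returns a color.
The answers to all possible queries must fit together into one proper coloring, although
different queries share nothing except a random seed.

On bounded-degree graphs, many efficient LCAs come from fast distributed algorithms.
An algorithm with $r$ rounds can be simulated with $\Delta^{O(r)}$ probes, where $\Delta$ is the maximum
degree~\cite{PR07}. For problems that need $\Theta(\log n)$ rounds this simulation may read the whole
graph, and much less is known.

The basic example is coloring a tree with a number of colors that does not depend on $\Delta$.
Its distributed complexity is $\Theta(\log n)$~\cite{Lin92,BE10}.
The difficulty is that the tree is not rooted, and a vertex far from the leaves does not know which way is up.
Brandt, Grunau and Rozho\v{n}~\cite{BGR21} studied this problem in the \textsc{volume}
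model~\cite{RS20}, where the probed region must stay connected.
They proved that its deterministic complexity is $\Theta(n)$, and left it open to prove any polynomial
lower bound for randomized algorithms or to find an efficient one.
Mitrovi\'c, Rubinfeld and Singhal~\cite{MRS24} later obtained the first sublinear LCAs known to us.
They orient a tree with out-degree $r$ using $\Delta n^{1-\log_\Delta r+o(1)}$ probes, and by the same
method they $4$-color trees with sublinearly many probes.
This leaves room for anything between polylogarithmic and almost linear complexity.

\subsection{Our main results}

We determine the randomized complexity of the problem up to a factor $O(\log\log n)$ in the exponent.
It is neither polylogarithmic nor polynomial.
In the next two statements the degree bound and the accuracy are constants.

\begin{theorem}[Main Theorem 1 (informal)]
Forests can be $3$-colored by an LCA that makes $2^{O(\sqrt{\log n}\,\log\log n)}$ probes.
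For every $c$ and every sufficiently large degree bound, an LCA that $c$-colors trees must make
$2^{\Omega(\sqrt{\log n})}$ probes.
\end{theorem}

The upper bound comes from an algorithm that works on arbitrary graphs.

\begin{theorem}[Main Theorem 2 (informal)]
Let a feasible system of linear inequalities over $[-1,1]^n$ be given, with boundedly many nonzero entries
in each row and column.
An LCA with $2^{O(\sqrt{\log n}\,\log\log n)}$ probes gives access to a point that violates no
normalized inequality by more than $\eps$.
With the same number of probes one can orient a graph of arboricity $\alpha$ with out-degree at most $2\alpha$.
\end{theorem}

Our algorithms keep no state between queries and use a polylogarithmic seed.
They also work in the \textsc{volume} model.
For coloring forests, and for orientations with fixed $\alpha$, the number of probes stays $n^{o(1)}$ for
all $\Delta\le 2^{(\log n)^{1/9}}$.
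The lower bound holds even with shared randomness and with probes to arbitrary vertices.
It applies to orientations and linear programs as well.

\subsection{Techniques}

Our probe bound resembles the way Alon, Rubinfeld, Vardi and Xie~\cite{ARVX12} bound the query tree of the
random-order method of Nguyen and Onak~\cite{NO08}.
They cut the tree into levels.
When there are more levels than neighbors, a vertex has on average less than one child on its own level.
Each level is then a subcritical branching process and costs a logarithmic factor, and these factors multiply.

Our query tree has a similar shape.
The computation is arranged in $L$ levels.
Inside a level the recursion does not branch: it follows random walks of length $t$.
Everything that needs real branching is delegated to the level below.
The query tree therefore has size $(\log n)^{O(L)}$.
The task is to make $L\approx\sqrt{\log n}$ levels do the work of $\log n$ distributed rounds.

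All our problems reduce to splitting each edge fractionally between its endpoints, subject to a list of
linear constraints at each vertex.
On a given level, every vertex guesses one convex combination of its constraints, and the variables are
allowed to leave their range.
The guesses define a random walk.
We show that the expected rewards of this walk give a solution that nearly satisfies the guessed
constraint at all but a $2^{-\Omega(t)}$ fraction of the vertices. Two obstacles remain.

The first is that guesses can be wrong.
A vertex has few constraints, so there is only a bounded amount for it to learn, and on most levels it
learns almost nothing.
This is our counterpart of the observation in~\cite{ARVX12} that few neighbors matter on any one level.
We update the guesses by multiplicative weights~\cite{AHK12}, with one learner per state of the walk as
in~\cite{EKM09}. The payoffs are logarithmic, as in portfolio selection~\cite{Cov91}, which keeps the
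total regret bounded. This part needs $L=\Omega(t)$.

The second obstacle is that the exceptional vertices could be the same on every level.
We multiply their weights by $2^{\Theta(t)}$, in the spirit of Clarkson's reweighting~\cite{Cla95}.
We also confine each walk to vertices of similar weight, using the shifting technique of~\cite{HM85}.
A vertex can then be exceptional only $O((\log n+L)/t)$ times.
This part needs $L=\Omega((\log n)/t)$, and the two requirements balance at $t\approx\sqrt{\log n}$.

For the lower bound we build a random tree in which half of the edges lead to a dead end, at a random
depth between $0$ and $\Theta(\log n)$.
A short recurrence shows that reaching depth $\Theta(\log n)$ takes $2^{\Omega(\sqrt{\log n})}$ probes.
A cheaper algorithm cannot tell the tree from an infinite one.
Like Linial~\cite{Lin92}, we then obtain a contradiction on a graph of large girth.

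\subsection{Other related work}

LCAs with polylogarithmic probe complexity are known on bounded-degree graphs for maximal independent
set~\cite{RTVX11,ARVX12,Gha22} and for the Lov\'asz Local Lemma under a polynomial criterion~\cite{BGR21}.
These problems have sublogarithmic distributed complexity.
The possible probe complexities of locally checkable problems are studied in~\cite{RS20,BGR21,Pen26}.
Some bound on the degree is needed for results like ours: orienting forests of unbounded degree with
out-degree $r$ takes $\Omega(\sqrt n/r)$ probes~\cite{MRS24}.

For sparse packing and covering programs, constantly many distributed rounds approximate the
objective~\cite{KMW06}, and this yields constant-probe algorithms~\cite{PR07}.
Such guarantees concern a sum over the whole graph, whereas ours concern each constraint separately.
Andoni, Krauthgamer and Pogrow~\cite{AKP19} prove a polynomial lower bound for estimating a coordinate of
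the exact solution of a sparse linear system.
There is no conflict with our theorem, which asks only for a small residual.
Decoy structures that mislead an exploring algorithm were used in LCA lower bounds for matching by
Behnezhad, Roghani and Rubinstein~\cite{BRR23}.

\subsection{Organization}

Section~\ref{Sec:prelim} fixes the model and lists the known results we use.
Section~\ref{Sec:split} contains the main technical result, an LCA for edge splitting.
We apply it to linear programs and orientations in Section~\ref{Sec:lp}, and to tree coloring in
Section~\ref{Sec:color}. Section~\ref{Sec:lower} proves the lower bound.

\section{Preliminaries}\label{Sec:prelim}

We write $\log$ for the binary logarithm, $\ln$ for the natural one, and $a_+=\max\{a,0\}$.
Graphs are simple and undirected, and $\Delta\ge2$ is a known bound on the degree.
The set of neighbors of $v$ is $N(v)$, and $N^+(v)=N(v)\cup\{v\}$.

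\subsection{Local computation algorithms}

The vertices of the input graph have distinct identifiers in $\{1,\dots,n\}$.
A \emph{probe} names an identifier. It returns the sorted list of neighbors of that vertex, together with
any input stored there. Charging for each neighbor separately would change our bounds by a factor
$O(\Delta)$.

\begin{definition}[LCA~\cite{RTVX11,ARVX12}]
An LCA with $q$ probes and error $\delta$ receives $n$, a random seed and a query.
It makes at most $q$ probes and returns the queried part of the output.
For every input, with probability at least $1-\delta$ over the seed, the answers to all queries together
form a legal solution.
\end{definition}

The answers depend only on the input and the seed, so such an algorithm is query oblivious and
parallelizable in the sense of~\cite{ARVX12}.
In the \textsc{volume} model the probed set must be connected, and the seed is replaced by private random
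bits stored at the vertices.
When we mention time or working space, we count real numbers and operations on them, including $\exp$ and
$\ln$, at unit cost. The bounds on probes and seed length do not depend on this convention.

\subsection{Known results}

\begin{theorem}[\cite{Hoe63}]\label{thm:hoeffding}
If $X\in[-1,1]$, then $\Exp e^{\lambda X}\le e^{\lambda\Exp X+\lambda^2/2}$.
The mean of $s$ independent variables with values in an interval of length $I$ exceeds its expectation by
$a$ with probability at most $e^{-2sa^2/I^2}$, and the same holds for the lower tail.
\end{theorem}

\begin{theorem}[\cite{CV86,GPS88}]\label{thm:GPS}
In $O(\log^* n)$ deterministic distributed rounds one can $3$-color a rooted forest, and one can find a
maximal independent set in a graph of maximum degree $2$.
\end{theorem}

\begin{theorem}[\cite{LPS88}]\label{thm:LPS}
Let $\Delta-1$ be a prime congruent to $1$ modulo $4$.
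There are $\Delta$-regular graphs of arbitrarily large girth in which every adjacency eigenvalue other
than the largest has absolute value at most $2\sqrt{\Delta-1}$.
\end{theorem}

\section{Splitting edges with a small query tree}\label{Sec:split}

\subsection{The problem and the main bound}

Let $G$ be a graph on $n$ vertices. Isolated vertices play no role and are ignored.

\begin{definition}[Splitting system]
A \emph{splitting} assigns a number $x(v,u)\in[-1,1]$ to each ordered pair of adjacent vertices, with
$x(v,u)=-x(u,v)$. We call $(1+x(v,u))/2$ the \emph{share} of $v$ in the edge $vu$.
A \emph{constraint} at $v$ is a pair $(y,b)$, where $y$ is a probability distribution on $N(v)$ and
$b\in[-1,1]$. A \emph{splitting system} stores a list of at most $m$ constraints at each vertex, where $m\ge1$.
A splitting is \emph{$\eps$-feasible} if
\[
\sum_{u\in N(v)}y(u)\,x(v,u)\le b+\eps
\]
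for every vertex $v$ and every constraint $(y,b)$ at $v$.
The system is \emph{feasible} if it has a $0$-feasible splitting.
\end{definition}

\begin{theorem}\label{thm:split}
Let $0<\eps\le1$ and $M=m+\Delta$.
There is an LCA with error $1/n$ that computes an $\eps$-feasible splitting of any feasible splitting
system. It makes $(\Delta\,\eps^{-1}\log n\,\log M)^{O(L)}$ probes, where
\[
L=O\Bigl(\eps^{-6}\log^2(\Delta/\eps)\,\log M\cdot\bigl(\sqrt{\log n}+\eps^{-2}\log^2(\Delta/\eps)\bigr)\Bigr).
\]
For constant $\Delta$, $m$ and $\eps$, the number of probes and the time are
$2^{O(\sqrt{\log n}\,\log\log n)}$, and the seed length and the working space are polylogarithmic in $n$.
\end{theorem}

Throughout the proof, $x^*$ is a fixed $0$-feasible splitting, which the algorithm does not know.
We append the constraints $x(v,u)\le1$, for $u\in N(v)$, to the list of $v$.
Each list now has at most $M$ entries, and $M\ge3$. The parameters are
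\begin{gather*}
\lambda=\frac{\eps}{50},\qquad \eta=\frac{\lambda^2}{4\Delta},\qquad
R=2+\frac{1}{2\lambda}\ln\Bigl(1+\frac1\eta\Bigr),\qquad
w=\Bigl\lceil\sqrt{\log n}+\frac{2R\log(\Delta+2)}{\lambda}\Bigr\rceil,\\
t=\Bigl\lceil\frac{2w}{\lambda^2}\Bigr\rceil,\qquad
\kappa=\frac{\lambda}{2R^2t},\qquad
L=\Bigl\lceil\frac{\ln M}{\kappa\lambda}\Bigr\rceil,\qquad
s=\Bigl\lceil 2\Bigl(\frac{Rt}{\lambda}\Bigr)^2\ln(2n^2wL)\Bigr\rceil .
\end{gather*}
Since $L\ge 2R^2t/\lambda^2\ge 2Rw/\lambda$ and $w^2\ge\log n$, we have
\begin{equation}\label{eq:param}
\frac{\log n+L\log(\Delta+2)}{wL}\le\frac{\lambda}{2R}+\frac{\lambda}{2R}=\frac\lambda R .
\end{equation}

\subsection{Arranging the computation in levels}

The levels are numbered $0,\dots,L-1$.
At the start of a level, each vertex $v$ has an integer \emph{height} $h(v)$ and a probability distribution
$\pi_v$ on its list. Initially $h(v)=0$ and $\pi_v$ is uniform.
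We describe one level and omit its index. Let
\[
p(v,u)=\sum_{(y,b)}\pi_v(y,b)\,y(u),\qquad \beta(v)=\sum_{(y,b)}\pi_v(y,b)\,b .
\]
Then $p(v,\cdot)$ is a distribution on $N(v)$ and $|\beta(v)|\le1$. Averaging the constraints at $v$ gives
\begin{equation}\label{eq:feas}
\sum_{u}p(v,u)\,x^*(v,u)\le\beta(v).
\end{equation}

\paragraph{Blocks.}
The next three steps are carried out for every \emph{shift} $\sigma\in\{0,\dots,w-1\}$.
Partition the vertices into \emph{blocks} according to the value of $\lfloor(h(v)+\sigma)/w\rfloor$.
An edge is \emph{cut} if its endpoints lie in different blocks. For adjacent $v$ and $u$ put
\[
\begin{array}{lll}
\tau(v,u)=u, & z(v,u)=\dfrac1{2\lambda}\ln\dfrac{p(u,v)+\eta}{p(v,u)+\eta}, & \text{if $vu$ is not cut,}\\[3mm]
\tau(v,u)=v, & z(v,u)=-1, & \text{if $vu$ is cut.}
\end{array}
\]
In both cases $|z(v,u)|\le R-1$.

\paragraph{Walks.}
A walk standing at $v$ draws a neighbor $u$ from $p(v,\cdot)$, earns the \emph{reward} $z(v,u)-\beta(v)$,
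and moves to $\tau(v,u)$. It never leaves its block, and each reward lies in $[-R,R]$.
Let $r_1,r_2,\dots$ be the successive rewards, and let $\Exp_v$ denote expectation for the walk started at
$v$. Define
\[
U(v)=\Exp_v\Bigl[\sum_{j=1}^t\Bigl(1-\frac jt\Bigr)r_j\Bigr].
\]
Let $\hat U(v)$ be the empirical mean of the sum in brackets over $s$ walks from $v$, whose random choices
are read from the seed. We always have $|\hat U(v)|\le Rt/2$, so $F(v)=1+\kappa\hat U(v)$ lies in $[1/2,3/2]$.

\paragraph{Proposals.}
Define
\begin{align*}
\xi_\sigma(v,u)&=z(v,u)+\frac1\kappa\ln\frac{F(\tau(v,u))}{F(v)},\\
\rho_\sigma(v)&=\sum_u p(v,u)\Bigl(z(v,u)+\hat U(\tau(v,u))-\hat U(v)\Bigr)-\beta(v).
\end{align*}
On an uncut edge $\xi_\sigma(v,u)=-\xi_\sigma(u,v)$, and on a cut edge both values are $-1$.

\paragraph{Updates.}
Let $\xi$ be the average of $\xi_\sigma$ over the $w$ shifts.
Call $v$ \emph{flagged} if $\rho_\sigma(v)>7\lambda$ for some $\sigma$.
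The state of $v$ for the next level is
\begin{align}
h'(v)&=\max\Bigl\{\max_{u\in N^+(v)}h(u),\ \ h(v)+w\cdot[\,v\text{ is flagged}\,]\Bigr\},\label{eq:h}\\
\pi'_v(y,b)&=\frac{\pi_v(y,b)}{Z(v)}\exp\Bigl(\kappa\Bigl(\sum_u y(u)\,\xi(v,u)-b\Bigr)\Bigr),\label{eq:pi}
\end{align}
where $Z(v)$ is the normalizing constant.

\paragraph{Output.}
Let $X(v,u)$ be the average of $\xi_\sigma(v,u)$ over all $Lw$ pairs of a level and a shift, with the value
$-1$ replaced by $0$ whenever the edge is cut. Then $X(v,u)=-X(u,v)$.
The output $x(v,u)$ is the point of $[-1,1]$ nearest to $X(v,u)$.

\medskip
Call a level \emph{accurate} if $|\hat U(v)-U(v)|\le\lambda$ for all vertices and all shifts.
The analysis rests on two lemmas.

\begin{lemma}\label{lem:few}
On an accurate level, for every shift $\sigma$ and every block $B$ of that shift, at most $|B|/(w4^w)$
vertices $v\in B$ have $\rho_\sigma(v)>7\lambda$.
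\end{lemma}

\begin{lemma}\label{lem:Z}
On an accurate level, $\ln Z(v)\le3\kappa R$ for every $v$, and $\ln Z(v)\le16\kappa\lambda$ if $v$ is not flagged.
\end{lemma}

We first deduce that the output is $\eps$-feasible whenever all levels are accurate.
Let $\Phi=\sum_v2^{h(v)}$. Heights within a block differ by less than $w$.
By Lemma~\ref{lem:few}, the vertices flagged by one shift therefore contribute at most
$2^w\Phi/(w4^w)$ to $\Phi$, and all flagged vertices together contribute at most $2^{-w}\Phi$.
By~\eqref{eq:h}, the next value of $\Phi$ is at most $(\Delta+1)\Phi+2^w\cdot2^{-w}\Phi=(\Delta+2)\Phi$.
Hence no height ever exceeds $\log n+L\log(\Delta+2)$.
Heights never decrease, so~\eqref{eq:param} has two consequences.
\begin{enumerate}
\item[(i)] Each vertex is flagged on at most a $\lambda/R$ fraction of the levels, because every flag raises
its height by at least $w$.
\item[(ii)] Each edge is cut for at most a $2\lambda/R\le\lambda$ fraction of the pairs of a level and a shift.
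Indeed, suppose the heights of its endpoints differ by $d$ on some level.
Then at most a $d/w$ fraction of the shifts cut it, and the lower endpoint rises by at least $d$.
\end{enumerate}

Now fix a constraint $(y,b)$ at $v$, and write $\xi^i$ and $Z^i$ for the quantities on level $i$.
The probability of this constraint under $\pi_v$ starts at $1/M$ or more and ends at $1$ or less.
By~\eqref{eq:pi},
\[
\kappa\sum_{i<L}\Bigl(\sum_uy(u)\,\xi^i(v,u)-b\Bigr)\le\ln M+\sum_{i<L}\ln Z^i(v).
\]
By Lemma~\ref{lem:Z} and (i), the right side is at most $\kappa L(\lambda+16\lambda+3\lambda)$.
By (ii), replacing $-1$ by $0$ on cut edges adds at most $\lambda$ to the average. Thus
\[
\sum_uy(u)X(v,u)\le b+21\lambda .
\]
The appended constraints and antisymmetry now give $|X(v,u)|\le1+21\lambda$.
So passing from $X$ to $x$ changes each value by at most $21\lambda$, and $x$ is $42\lambda$-feasible.
Since $42\lambda<\eps$, this proves the claim.

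\subsection{Proof of Lemma~\ref{lem:few}}

Fix the shift and the block $B$, and let $Y=r_1+\dots+r_t$.
If $v_1$ is the position of the walk after one step, the Markov property gives
\[
\Exp_v[r_1+U(v_1)]-U(v)
=\Exp_v\Bigl[r_1+\sum_{j=2}^{t}\Bigl(1-\frac{j-1}t\Bigr)r_j-\sum_{j=1}^t\Bigl(1-\frac jt\Bigr)r_j\Bigr]
=\frac{\Exp_vY}{t}.
\]
Replacing $U$ by $\hat U$ on the left yields $\rho_\sigma(v)$. So on an accurate level
\begin{equation}\label{eq:rho}
\bigl|\rho_\sigma(v)-\Exp_vY/t\bigr|\le2\lambda .
\end{equation}

We bound the exponential moment of $Y$ by an eigenvalue, as in Chernoff bounds for Markov
chains~\cite{Gil98}. We have $\Exp_ve^{\lambda Y}=(Q^t\one)(v)$, where $Q$ is the $B\times B$ matrix
\[
Q(v,v')=\sum_{u:\ \tau(v,u)=v'}p(v,u)\,e^{\lambda(z(v,u)-\beta(v))}.
\]
Write $\tilde p=p+\eta$, and let $D$ be the diagonal matrix with entries $e^{-\lambda\beta(v)}$.
Let $S$ be the symmetric matrix with
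\[
S(v,u)=\sqrt{\tilde p(v,u)\,\tilde p(u,v)}\ \text{ for uncut edges $vu$},\qquad
S(v,v)=e^{-\lambda}\sum_{u:\ vu\text{ cut}}p(v,u),
\]
and with all other entries zero. By the choice of $z$, we have $Q\le DS$ entrywise.

Feasibility enters in the following estimate. Let $f$ be a real vector indexed by $B$.
Since $x^*(v,u)+x^*(u,v)=0$, every uncut edge satisfies
\[
2f(v)f(u)S(v,u)\le f(v)^2\,\tilde p(v,u)\,e^{\lambda x^*(v,u)}+f(u)^2\,\tilde p(u,v)\,e^{\lambda x^*(u,v)} .
\]
For cut edges we use $e^{-\lambda}\le e^{\lambda x^*(v,u)}$. Summing,
\[
f^{T}Sf\le\sum_{v\in B}f(v)^2\sum_{u\in N(v)}\tilde p(v,u)\,e^{\lambda x^*(v,u)} .
\]
By Theorem~\ref{thm:hoeffding} and~\eqref{eq:feas}, the inner sum is at most
\[
e^{\lambda\beta(v)+\lambda^2/2}+\Delta\eta e^\lambda
\le e^{\lambda\beta(v)}\Bigl(e^{\lambda^2/2}+\frac{\lambda^2}2\Bigr)\le e^{\lambda\beta(v)+\lambda^2}.
\]
Hence $f^TSf\le e^{\lambda^2}f^TD^{-1}f$ for all $f$.
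The matrix $\Gamma=D^{1/2}SD^{1/2}$ is symmetric and nonnegative, so its norm equals its largest
eigenvalue, which is at most $e^{\lambda^2}$. Therefore
\begin{equation}\label{eq:moment}
\sum_{v\in B}\Exp_ve^{\lambda Y}\le\one^T(DS)^t\one=(D^{1/2}\one)^T\,\Gamma^t\,(D^{-1/2}\one)
\le|B|\,e^{\lambda+\lambda^2t}.
\end{equation}

Suppose $\rho_\sigma(v)>7\lambda$. Then $\Exp_vY>5\lambda t$ by~\eqref{eq:rho}.
As $Y\le Rt$, the event $Y\ge3\lambda t$ has probability at least $2\lambda/R$, and so
$\Exp_ve^{\lambda Y}\ge(2\lambda/R)e^{3\lambda^2t}$.
By~\eqref{eq:moment}, the number of such $v$ in $B$ is at most
\[
|B|\,\frac R\lambda\,e^{-2\lambda^2t}\le|B|\,w\,e^{-4w}\le\frac{|B|}{w4^w}.
\]
This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:Z}}

Let $Z_\sigma(v)$ be defined like $Z(v)$, with $\xi_\sigma$ in place of $\xi$.
By H\"older's inequality, $\ln Z(v)$ is at most the average of $\ln Z_\sigma(v)$ over the shifts.
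So it suffices to treat one shift.

Draw $(y,b)$ from $\pi_v$, then draw $u$ from $y$, and put $a=z(v,u)-b$ and $v'=\tau(v,u)$.
Jensen's inequality, applied to each distribution $y$, gives
\[
Z_\sigma(v)\le\Exp\,e^{\kappa(\xi_\sigma(v,u)-b)}=\frac{\Exp[e^{\kappa a}F(v')]}{F(v)} .
\]
Since $|a|\le R$ and $\kappa R\le1$, we have $e^{\kappa a}\le1+\kappa a+\kappa^2R^2$.
Using $|\hat U|\le Rt/2$ and $F\le3/2$, we get
\[
e^{\kappa a}F(v')\le F(v')+\kappa a+\tfrac12\kappa^2R^2t+\tfrac32\kappa^2R^2
\le F(v')+\kappa a+\kappa\lambda .
\]
The expectation of the right side is exactly $F(v)+\kappa\rho_\sigma(v)+\kappa\lambda$.
As $F(v)\ge1/2$, it follows that
\[
\ln Z_\sigma(v)\le2\kappa\,(\rho_\sigma(v)+\lambda)_+ .
\]
If $v$ is not flagged, this is at most $16\kappa\lambda$.
In all cases $\rho_\sigma(v)\le R+2\lambda$ by~\eqref{eq:rho}, so it is at most $3\kappa R$. \qed

\subsection{The seed and the size of the query tree}

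Each level has its own part of the seed. This part consists of $st$ independent strings of
$\ell=\lceil\log(2\Delta Rt^2/\lambda)\rceil$ bits, one for each step of each of the $s$ walks.
The \emph{same} strings serve all starting vertices and all shifts.
As in~\cite{ARVX12}, independence is needed only within one local experiment, because different
experiments are combined by a union bound.

With $\ell$ bits one can sample from $p(v,\cdot)$ up to total variation distance $\Delta2^{-\ell}$.
This changes the expectation of $\hat U(v)$ by at most $t\Delta2^{-\ell}\cdot Rt\le\lambda/2$.
Condition on the earlier levels. By Theorem~\ref{thm:hoeffding}, $\hat U(v)$ is farther than $\lambda/2$
from its expectation with probability at most $2\exp(-s\lambda^2/(2R^2t^2))\le1/(n^2wL)$.
So all levels are accurate with probability at least $1-1/n$.
The same calculation applies if the walks from $v$ use private bits stored at $v$.

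\begin{figure}[t]
\begin{center}
\fbox{\begin{minipage}{5.6in}
\small
\textbf{State}$(i,v)$\\
Input: a level $i\in\{0,\dots,L\}$ and a vertex $v$\\
Output: $h(v)$ and $\pi_v$ at the start of level $i$, and the partial sums defining $X(v,\cdot)$
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Probe $v$. If $i=0$, return height $0$, the uniform distribution and empty sums.
\item Call \textbf{State}$(i-1,u)$ for every $u\in N^+(v)$.
\item For every shift $\sigma$ and every $u\in N^+(v)$, compute $\hat U(u)$ from the $s$ walks of level $i-1$.
In each step of a walk, call \textbf{State}$(i-1,\cdot)$ on the current vertex and on the drawn neighbor.
\item Compute $\xi_\sigma(v,\cdot)$ and $\rho_\sigma(v)$ for all $\sigma$. Apply~\eqref{eq:h}
and~\eqref{eq:pi}, update the sums, and return.
\end{enumerate}
\end{minipage}}
\end{center}
\caption{The LCA for splitting systems. A query $(v,u)$ is answered from \textbf{State}$(L,v)$.}
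\label{Fig:state}
\end{figure}

The algorithm is shown in Figure~\ref{Fig:state}.
Every call makes one probe and at most $K=(\Delta+1)(1+2wst)$ calls to the level below.
The query tree thus has at most $2K^L$ nodes, and $K$ is polynomial in $\Delta$, $1/\eps$, $\log n$ and $\log M$.
The probed set is connected.
The recursion has depth $L$, and for constant $\Delta$, $m$ and $\eps$ each call stores
polylogarithmically many numbers. This finishes the proof of Theorem~\ref{thm:split}.

\section{LCAs for \emph{Linear Programming} and \emph{Edge Orientation}}\label{Sec:lp}

\subsection{Sparse linear programs}

Consider a system $A\theta\le b$ that has a solution $\theta^*$ with all coordinates in $[-1,1]$.
Assume that each row of $A$ has $\ell_1$-norm $1$, and that each row and each column has at most $\Delta$
nonzero entries. Then $b_i\ge-1$, and we may assume $b_i\le1$.
Let $G$ be the bipartite graph that joins row $i$ to column $j$ when $A_{ij}\ne0$.
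A probe to a row or column reveals its nonzero entries, and a probe to row $i$ also reveals $b_i$.

We define a splitting system on $G$. Row $i$ has the constraint $\sum_j|A_{ij}|\,x(i,j)\le b_i$.
Column $j$ has the constraint $\frac12x(j,i)+\frac12x(j,i')\le0$ for all rows $i,i'$ with $A_{ij}>0>A_{i'j}$.
Setting $x(i,j)=\mathrm{sign}(A_{ij})\,\theta^*_j$ shows that the system is feasible.

Let $x$ be an $(\eps/3)$-feasible splitting.
Let $\theta_j$ be the minimum of $x(i,j)$ over the rows with $A_{ij}>0$, or $1$ if there is no such row.
If $A_{ij}>0$, then $\theta_j\le x(i,j)$.
If $A_{i'j}<0$, then $-\theta_j\le x(i',j)+2\eps/3$. This is trivial when $\theta_j=1$, and otherwise it
follows from a constraint of column $j$.
Multiplying by the absolute values of the coefficients and summing along a row gives the following.

\begin{theorem}\label{thm:lp}
Fix $\Delta$ and $\eps>0$. Let $A\theta\le b$ be a system as above, with $n$ rows and columns in total.
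There is an LCA with error $1/n$ and $2^{O(\sqrt{\log n}\,\log\log n)}$ probes that gives access to a
vector $\theta$, with coordinates in $[-1,1]$, such that $(A\theta)_i\le b_i+\eps$ for every row $i$.
\end{theorem}

\subsection{Orientations}

Let $G$ have arboricity at most $\alpha$, where $\alpha$ is a known integer.
Require that the shares of a vertex in any $2\alpha+1$ of its edges sum to at most $\alpha$.
These are constraints with $y$ uniform on $2\alpha+1$ neighbors and $b=-1/(2\alpha+1)$, so we may take
$m=\Delta^{2\alpha+1}$.
The system is feasible: write $G$ as a union of $\alpha$ rooted forests, and give each edge entirely to its
child endpoint.

Apply Theorem~\ref{thm:split} with $\eps=1/(2\alpha+2)$.
Direct an edge from $v$ to $u$ if $x(v,u)>0$, and break ties by identifiers.
If $v$ had $2\alpha+1$ outgoing edges, the average of $x(v,\cdot)$ over them would be at least $0>b+\eps$.
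For fixed $\alpha$ we have $L=O(\log^3\Delta\,(\sqrt{\log n}+\log^2\Delta))$. We have shown:

\begin{theorem}\label{thm:orient}
Fix $\alpha$. There is an LCA with error $1/n$ that orients every graph of arboricity at most $\alpha$ with
out-degree at most $2\alpha$.
It makes $2^{O(\sqrt{\log n}\,\log\log n)}$ probes for constant $\Delta$, and $n^{o(1)}$ probes for
$\Delta\le2^{(\log n)^{1/9}}$.
\end{theorem}

\section{LCA for \emph{Tree Coloring}}\label{Sec:color}

Let $G$ be a forest. Theorem~\ref{thm:orient} splits it into two rooted forests, so Theorem~\ref{thm:GPS}
already gives nine colors. To reach three we use the fractional solution itself.

\paragraph{Step 1: splitting the edges.}
Require that the shares of a vertex in any two or three of its edges sum to at most $1$.
This is a splitting system with $m\le\Delta^3$, and rooting $G$ shows that it is feasible.
Theorem~\ref{thm:split} with $\eps=1/40$ gives a splitting in which every such sum is less than $1.04$.

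Call an edge \emph{balanced} if both of its shares are at least $0.35$.
Every other edge is \emph{owned} by the endpoint whose share exceeds $0.65$.
A vertex has at most two balanced edges and owns at most one edge.
If it owns an edge, then it has at most one balanced edge.
So the balanced edges form disjoint paths, and interior vertices of these paths own nothing.
We regard a vertex with no balanced edge as a path with one vertex.

Suppose both ends of a path with $j\ge2$ vertices own an edge.
Add up the shares of its vertices in the path edges and in these two owned edges.
Each vertex contributes two shares, so $(j-1)+1.3<1.04j$. Hence $j\ge8$.

\paragraph{Step 2: forming a rooted forest.}
Call a vertex \emph{deep} if it is at distance at least $2$ from both ends of its path.
Let $I$ be a maximal independent set of the graph formed by the deep vertices and the balanced edges
between them.
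Deleting $I$ breaks the paths into pieces with at most four vertices.
By Step~1, each piece contains at most one vertex that owns an edge.

Direct the edges of each piece toward that vertex, or toward its smallest identifier if there is none.
Direct every owned edge away from its owner.
Every vertex now has at most one outgoing edge, and we call the head of this edge its parent.
We obtain a rooted forest $G'$ in which the vertices of $I$ are roots.
It contains all edges of $G$ except the two balanced edges at each vertex of $I$.

\paragraph{Step 3: coloring and repairing.}
Color $G'$ with three colors.
Then let every non-root take the old color of its parent, and let every root take a color different from
its own old color. The coloring of $G'$ is still proper, and now siblings have the same color.

Recolor each $v\in I$ with a color not used by its two neighbors on its path.
Finally, recolor each child $u$ of a vertex $v\in I$ with a color that differs from the new color of $v$
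and from the common color of the children of $u$.

\medskip
We check the edges at recolored vertices.
The two path neighbors of $v\in I$ are interior vertices outside $I$.
They own nothing, so they are not children of vertices of $I$, and they keep their colors.
All other neighbors of $v$ are its children, which avoid its new color.
A child $u$ of $v$ owns the edge $uv$, so it is not an interior vertex.
Hence all edges at $u$ belong to $G'$.
The children of $u$ are not roots and their parent is not in $I$, so they keep their colors.
The coloring is therefore proper.

By Theorem~\ref{thm:GPS}, Steps 2 and 3 take $O(\log^*n)$ deterministic distributed rounds.
Simulating them at one vertex takes $\Delta^{O(\log^*n)}$ queries to the splitting. This gives the upper
bound in our first main theorem.

\begin{theorem}\label{thm:color}
There is an LCA with error $1/n$ that properly $3$-colors every $n$-vertex forest of maximum degree $\Delta$.
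For constant $\Delta$ it makes $2^{O(\sqrt{\log n}\,\log\log n)}$ probes and uses a polylogarithmic seed and
polylogarithmic space. For $\Delta\le2^{(\log n)^{1/9}}$ it makes $n^{o(1)}$ probes.
\end{theorem}

\section{A lower bound for \emph{Tree Coloring}}\label{Sec:lower}

\begin{theorem}\label{thm:lower}
For every $c\ge2$ there is a constant $\Delta$ such that every LCA with error at most $1/(10c)$ that
$c$-colors $n$-vertex trees of maximum degree $\Delta$ makes $2^{\Omega(\sqrt{\log n})}$ probes.
\end{theorem}

Fix $\Delta\ge64c^2$ such that $\Delta-1$ is a prime congruent to $1$ modulo $4$. For large $n$ put
\[
J=\Bigl\lfloor\tfrac13\log_\Delta n\Bigr\rfloor-1,\qquad k=\bigl\lceil\sqrt{2J}\,\bigr\rceil,\qquad
q_0=2^{\lfloor(J-1)/(2k)\rfloor}=2^{\Theta(\sqrt{\log n})}.
\]

\subsection{Trees with fuses}

Take an infinite tree of bounded degree without leaves.
Give each edge $e$ an independent \emph{fuse} $\phi(e)$.
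It equals $\infty$ with probability $1/2$, and it equals each of $0,\dots,J-1$ with probability $1/(2J)$.
Edges with an infinite fuse are called \emph{open}.

Given a root $v$, let $T(v)$ be the subtree of those vertices $x$ with the following property.
For every edge $e$ on the path from $v$ to $x$, the distance from the lower endpoint of $e$ to $x$ is at
most $\phi(e)$.
If all these inequalities are strict, then $x$ keeps all its children in $T(v)$. Otherwise $x$ is a leaf.
Note that $T(u)=T(v)$ when $uv$ is an open edge.

An \emph{explorer} is a randomized procedure that starts with only the root visited.
In one step it visits a child of a visited non-leaf, and learns whether this child is a leaf.
It may stop at any time.

\begin{lemma}\label{lem:search}
An explorer that makes at most $q$ steps visits a vertex of depth $J$ with probability at most $q/q_0$.
\end{lemma}

\begin{proof}
Let $a_0=0$ and
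\[
a_d=1+a_{d-1}+\frac1{2J}\sum_{j=0}^{d-2}a_j\qquad(d\ge1).
\]
We claim the following for $d\le J$ and every underlying tree.
If an explorer stops at the latest when it reaches depth $d$, then its expected number of steps is at least
$a_d$ times the probability that it reaches depth $d$. The case $d=0$ is trivial.

Let $d\ge1$, and let $x$ be a child of the root, joined to it by the edge $e$.
It suffices to prove the inequality when we count only steps to $x$ and its descendants, and only
successes in that subtree. We can then sum over $x$.
Condition on the explorer's coins and on all fuses other than those of $e$ and of the edges below $x$.
This determines whether $x$ is ever visited, and we may assume that it is.

Consider the run in which $\phi(e)$ is replaced by $\infty$. It induces an explorer of the subtree rooted
at $x$. Let $\gamma$ be the probability that this explorer reaches depth $d-1$ below $x$.
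For $j\le d-1$, let $C_j$ be its expected number of steps until it stops or first reaches depth $j$ below $x$.
By induction, $C_j\ge a_j\gamma$.

If $\phi(e)=j$, the true run agrees with this one until it first visits depth $j$ below $x$.
So if $\phi(e)=j\le d-2$, success is impossible and the expected cost is at least $C_j$.
If $\phi(e)\ge d-1$, which has some probability $P\le1$, then success has probability $\gamma$ and the
expected cost is $1+C_{d-1}$. The total expected cost is therefore at least
\[
P(1+a_{d-1})\gamma+\frac1{2J}\sum_{j=0}^{d-2}a_j\gamma\ \ge\ a_d\,P\gamma .
\]
Since $P\gamma$ is the probability of success, the claim follows.

The sequence $a_d$ is increasing and $a_1=1$.
For $d+k<d'\le d+2k$ we have $a_{d'}-a_{d'-1}\ge ka_d/(2J)$.
Hence $a_{d+2k}\ge a_d+k^2a_d/(2J)\ge2a_d$, and so $a_J\ge q_0$.
\end{proof}

\subsection{Running an LCA on the infinite tree}

Suppose an LCA makes $q\le q_0/(400c)$ probes, and fix its seed.
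Put fuses on the infinite $\Delta$-regular tree, and give its vertices independent uniform identifiers from
$\{1,\dots,n\}$.

The \emph{ideal run} from a vertex $v$ is defined as follows.
The LCA is queried on the identifier of $v$.
An identifier is \emph{known} if it belongs to $v$ or to a neighbor of an already probed vertex of $T(v)$.
A probe to a known identifier is answered according to $T(v)$.
Any other probe is answered according to the path that runs through all currently unknown identifiers in
increasing order.
We stop and output color $1$ if the LCA exceeds $q$ probes, or if a newly revealed vertex of $T(v)$ has an
identifier that has already occurred in the run. Let $\chi(v)$ be the output of the ideal run.

\begin{lemma}\label{lem:mono}
For any edge $uv$, $\Pr[\chi(u)=\chi(v)\mid uv\text{ is open}]\ge1/(8c)$.
\end{lemma}

\begin{proof}
The color $\chi(v)$ is a function of the isomorphism type of the labeled ball of radius $q+1$ around $v$.
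Take a graph from Theorem~\ref{thm:LPS} with girth greater than $2q+4$.
Let it have $\nu$ vertices and $\mu=\Delta\nu/2$ edges.
Label it with random fuses and identifiers, and color it by the same rule.
Each of its edges is open and monochromatic with the same probability as $uv$.

By the eigenvalue bound, twice the number of edges inside a vertex set $W$ is at least
$\Delta|W|^2/\nu-2\sqrt\Delta\,|W|$. So every $c$-coloring has at least
\[
\tfrac12\bigl(\Delta\nu/c-2\sqrt\Delta\,\nu\bigr)\ge\frac{\Delta\nu}{4c}=\frac\mu{2c}
\]
monochromatic edges.
For a fixed coloring, Theorem~\ref{thm:hoeffding} shows that fewer than a quarter of them are open with
probability at most $e^{-\Delta\nu/(32c)}\le e^{-2c\nu}$.
There are $c^\nu$ colorings. So with probability at least $1/2$, every coloring has at least $\mu/(8c)$
open monochromatic edges.
Hence $uv$ is open and monochromatic with probability at least $1/(16c)$.
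\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Condition on the edge $uv$ being open.
Let $H$ be the part of $T(u)=T(v)$ within distance $J$ of $\{u,v\}$. It has at most $n^{1/3}$ vertices.
Its identifiers are therefore distinct with probability $1-o(1)$.

The open edges leading away from $u$, other than $uv$, form a Galton--Watson process with generating
function $g(a)=((1+a)/2)^{\Delta-1}$.
Since $g(1/2)\le1/2$, it dies out with probability at most $g(1/2)=(3/4)^{\Delta-1}\le1/(100c)$.
If it survives, then $H$ has a vertex at distance exactly $J$ from $\{u,v\}$.

When the identifiers are distinct and such a vertex exists, we build an $n$-vertex tree $G$.
Arrange the identifiers not used in $H$ into a path, in increasing order.
Join a uniformly random vertex of this path to a vertex of $H$ at distance $J$ from $\{u,v\}$.
The tree $G$ has maximum degree at most $\Delta$.

The run of the LCA on $G$ with query $u$ coincides with the ideal run from $u$, unless one of the following
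happens in the ideal run.
\begin{enumerate}
\item[(a)] A vertex of $T(u)$ at distance $J$ from $u$ is probed.
The ideal run is an explorer, with the identifiers as its coins.
By Lemma~\ref{lem:search} this event has probability at most $2q/q_0$, where the factor $2$ accounts for
the conditioning on $uv$.
\item[(b)] A probe is answered from the path, and the probed identifier or one of its at most two reported
neighbors belongs to a vertex of $H$ that has not been revealed yet.
Unrevealed identifiers are uniform given the past, so this has probability at most $3q\,n^{1/3}/n=o(1)$.
\item[(c)] The path vertex that was joined to $H$ is probed.
This has probability at most $q/(n-n^{1/3})=o(1)$.
\end{enumerate}
The same holds for $v$. By Lemma~\ref{lem:mono}, the probability that $G$ is defined and that the LCA gives
$u$ and $v$ the same color is at least
\[
\frac1{8c}-\frac1{100c}-\frac{4q}{q_0}-o(1)>\frac1{10c}
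\]
for large $n$. This is true for every seed.
By averaging, there is a tree on which the LCA errs with probability greater than $1/(10c)$. \qed

\medskip
An orientation of a tree with out-degree $r$ splits it into $r$ rooted forests.
By Theorem~\ref{thm:GPS} it yields a $3^r$-coloring at the cost of a factor $\Delta^{O(\log^*n)}$ in probes.
So the bound $2^{\Omega(\sqrt{\log n})}$ also holds for orienting trees of large constant degree with any
fixed out-degree.
The splitting system for orientations is a sparse linear program, so the bound holds for the problem of
Theorem~\ref{thm:lp} too, when $\eps$ is a small constant and $\Delta$ is a large one.
For all three problems we leave open whether the factor $\log\log n$ in the exponent is necessary.

\end{document}
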